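# The molten phase of random RNA

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give each possible base pair of a chain of length $n$ an independent random weight, and sample a secondary structure with probability proportional to the product of its weights. Bundschuh and Hwa predicted that weak disorder leaves this model in a "molten" phase with the exponents of a homopolymer. We prove this prediction. The quenched free energy is $nF-\frac32\log n+c+o(1)$, pairing probabilities decay with exponent $3/2$, and the folded molecule converges to the Brownian excursion. For Gaussian or exponential pairing energies we also prove that the exponent $3/2$ fails at low temperature, so the model has a phase transition.

## 1. Introduction

A *structure* on $[n]=\{1,\dots,n\}$ is a set $\gamma$ of disjoint, noncrossing pairs $(i,j)$ with $i<j$. Let the weights $w_{ij}\ge0$ be independent copies of a random variable $w$, and put
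$$Z_n=\sum_\gamma\prod_{e\in\gamma}w_e,\qquad G_n(\gamma)=Z_n^{-1}\prod_{e\in\gamma}w_e .$$
Write $G_{ij}=G_n((i,j)\in\gamma)$. The *height* $h(t)$ counts pairs with $i\le t<j$, and is interpolated linearly between integers. The symbols $\mathbb E$ and $\|\cdot\|_s$ refer to the weights. The *pinching free energy* is
$$\Delta_n=\mathbb E\log Z_{2n}-2\,\mathbb E\log Z_n .$$

### Previous results

For constant weights $w=z$, one has $Z_n\sim C(1+2\sqrt z)^n n^{-3/2}$, and the rescaled height converges to the Brownian excursion [12]. In RNA the exponent $3/2$ goes back to de Gennes [8] and Stein and Waterman [15]. Fusy and Clote [7] showed that it persists for locally optimal structures. They treat random sequences through a stickiness parameter, which gives the *expected* number of structures. This need not describe a typical molecule.

Typical molecules have been studied in physics since Higgs [10]. Bundschuh and Hwa [3] introduced the model above, in particular with $w=e^{\beta X}$ and $X$ Gaussian. For small $\beta$ they predicted $\Delta_n\sim\frac32\log n$, pairing exponent $3/2$, and height of order $\sqrt n$. Their evidence was an exact calculation of $\mathbb EZ_n^2$ and simulations. They also gave a rare-region argument that this behaviour cannot persist at low temperature.

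Lässig and Wiese [14] and David and Wiese [6] developed a perturbative field theory of the transition. It predicts that $\mathbb EG_{ij}^2$ decays with exponent $3$ at high temperature. At low temperature it predicts the same exponent as for $\mathbb EG_{ij}$, which is called *locking*. Numerical studies include [1, 13] and, for exponential $X$, [11]. To my knowledge, the molten phase has not been proved to exist for any nonconstant $w$.

### Results

**Theorem 1 (molten phase).** Fix $z_0\ge1$ and $p\ge2$. There are $P,C<\infty$ and $\varepsilon_0>0$ such that the following hold whenever $z=\mathbb Ew\in[1/z_0,z_0]$ and $\|w/z-1\|_P\le\varepsilon_0$.

**(a)** There are constants $F$ and $c$ such that
$$\mathbb E\log Z_n=nF-\tfrac32\log n+c+o(1).$$
Unless $w$ is constant, $F<\log(1+2\sqrt z)=\lim n^{-1}\log\mathbb EZ_n$.

**(b)** For all $1\le i<j\le n$, with $\ell=j-i$,
$$G_{ij}=w_{ij}\Big(\frac{n}{\ell(n-\ell)}\Big)^{3/2}R_{ij},\qquad \|R_{ij}\|_p+\|R_{ij}^{-1}\|_p\le C .$$
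For $1\le k\le p$, the moment $\mathbb EG_{ij}^k$ is within constant factors of $\big(n/(\ell(n-\ell))\big)^{3k/2}$.

**(c)** There is $\sigma>0$ such that the law of $\big(h(nt)/(\sigma\sqrt n)\big)_{0\le t\le1}$ under $G_n$ converges weakly on $C[0,1]$, in probability, to the law of the standard Brownian excursion.

The disorder strength stays fixed as $n\to\infty$. Weights may vanish, so the theorem also covers the count of structures when each pair is allowed independently with probability close to one.

**Theorem 2 (phase transition).** Let $w=e^{\beta X}$, where $X$ is unbounded above and $\mathbb Ee^{\beta_1X}<\infty$ for some $\beta_1>0$.

**(a)** For all small $\beta>0$, Theorem 1 applies and $\Delta_n/\log n\to3/2$.

**(b)** There is $c>0$ such that $\liminf_n\Delta_n/\log n\ge c\beta$ for all $\beta\ge\beta_1$.

**(c)** If $X$ is standard exponential, then $\mathbb EG_{ij}^2\ge(1-1/\beta)\,\mathbb EG_{ij}$ for all $i,j,n$.

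For exponential energies, consider two independent folds of the same molecule. At high temperature each has on average order $\sqrt n$ pairs spanning the midpoint, and they share $O(1)$ of them. For $\beta>1$ the expected number shared is a fixed fraction of the expected total.

Theorem 1 is the main result. Theorem 2(b) makes the rare-region idea of [3] rigorous for this model. We do not prove that the critical temperature is unique. As in the analytic treatments [3, 14], the weights are independent and there is no minimum hairpin length. The correlated weights produced by a four-letter sequence are not covered.

### Idea of the proof

The reason given in [3] for the irrelevance of disorder is essentially that $\sum_{i\le0<j}(j-i)^{-3}<\infty$. A similar criterion gives weak disorder for directed polymers through a second moment bound [2]. That method fails here, because by Theorem 1(a) the geometric mean of $Z_n$ is exponentially smaller than $\mathbb EZ_n$.

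We instead compare the molecule with *the same molecule cut into blocks*, in an ensemble that allows unmatched parentheses. The ratio of the two partition functions has conditional mean exactly one. We bound it by induction on $n$. Each use of Hölder's inequality loses integrability, and Lemma 4 recovers it by bounding high positive and negative moments by a two-replica sum.

## 2. The open ensemble

Put
$$\omega_e=w_e/z=1+\xi_e,\qquad \varepsilon=\|\xi_e\|_P,\qquad q=\frac{\sqrt z}{1+2\sqrt z}.$$
For a set $S$ of pairs, $\omega_S$ and $\xi_S$ denote products over $S$. We write $\langle U\rangle=|U|+1$ and $\mu(f;E)=\mu(f\mathbf 1_E)$. Constants $c,C$ may depend on $z_0$ and the moment exponents. They do not depend on $n$.

**Words.** Let $U$ be a finite ordered set of sites. Every quantity attached to $U$ has the same law as for $[|U|]$, and a subscript $n$ stands for $[n]$.

Read a word $x\in\{+1,0,-1\}^U$ as a string of opening parentheses, dots and closing parentheses. Let $\gamma(x)$ be its set of matched pairs, $N$ its number of unmatched parentheses, and $D=\sum x_i$. Let $\mu^0$ make the letters independent, with probability $q$ for each of $\pm1$. Define
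$$Y_U=\mu^0(\omega_{\gamma}),\quad \mu_U(x)=\frac{\mu^0(x)\,\omega_{\gamma(x)}}{Y_U},\quad r_U=\mu_U(N=0),\quad y_U(\theta)=\mu_U(e^{i\theta D}).$$
Note that $Y_U=1$ if $|U|\le1$. Words with $N=0$ are structures, so
$$Z_U=(1+2\sqrt z)^{|U|}\,Y_U\,r_U,\qquad G_n=\mu_n(\,\cdot\mid N=0).\tag{1}$$

**Blocks.** A *partition* $\mathcal B$ with $k$ *cuts* divides $U$ into $k+1$ nonempty consecutive blocks. Let $\mu_{\mathcal B}=\bigotimes_B\mu_B$. Let $\mathcal F$ be generated by the weights inside blocks, and let $\Gamma\subset\gamma$ consist of the pairs joining different blocks. Put
$$M=M_{\mathcal B}=\frac{Y_U}{\prod_BY_B},\qquad g=g_{\mathcal B}=\mu_{\mathcal B}(N=0).$$
For two blocks we write $M(L,R)$. Directly from the definitions,
$$M=\mu_{\mathcal B}(\omega_\Gamma),\qquad r_UM=\mu_{\mathcal B}(\omega_\Gamma;N=0),\qquad g=\mathbb E[r_UM\mid\mathcal F].\tag{2}$$

Replacing both letters of a pair in $\Gamma$ by dots divides the $\mu_{\mathcal B}$-probability by $z$. It preserves $N$ and all other pairs. Hence both $\mu=\mu_{\mathcal B}$ and $\mu=\mu_{\mathcal B}(\cdot\mid N=0)$ satisfy
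$$\mu(\Gamma=S)\le z_0\,\mu(\Gamma=S\setminus\{e\})\qquad(e\in S).\tag{3}$$

**A Fourier formula.** The functions $\chi_a(\theta)=\sin((a+1)\theta)/\sin\theta$, $a\ge0$, form an orthonormal basis for $d\nu=\frac2\pi\sin^2\theta\,d\theta$ on $[0,\pi]$.

The unmatched letters of a word form a pattern $-\cdots-+\cdots+$. Under $\mu_U(\cdot\mid N=a)$ the $a+1$ patterns are equally likely. Thus $y_U=\mu_U(\chi_N/(N+1))$, which for real $\theta$ is real and bounded by $1$ in absolute value.

Given $N=a$, the path with steps $x$ started at $h$ stays nonnegative and ends at $h'$ with probability $1/(a+1)$ if $|h-h'|\le a\le h+h'$ and $a+h+h'$ is even. Otherwise this probability is zero. The indicator of these conditions is $\int\chi_a\chi_h\chi_{h'}\,d\nu$. So the transition matrix of a block $B$ is multiplication by $y_B$, and
$$\mu_{\mathcal B}(\text{the path from }h\text{ stays}\ge0\text{ and ends at }h')=\int\chi_h\chi_{h'}\prod_By_B\,d\nu .\tag{4}$$
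In particular $g=\int\prod_By_B\,d\nu$. Conditioning a block to have $a$ unmatched letters replaces its factor by $\chi_a/(a+1)$.

**Expansions.** For $T\subset U$ put $H_T=Y_U^{-1}\prod_JY_J$, where $J$ runs over the maximal intervals of $U\setminus T$. Thus $1/H_T$ is the $M$ of a partition with at most $2|T|$ cuts.

A *diagram* is a structure $S$ all of whose pairs join different blocks. It divides the sites other than its endpoints into *faces*, which may be empty. The face $f_e$ consists of the sites whose innermost covering pair is $e$, and $f_0$ consists of the uncovered sites. Each face $f$ inherits a partition from $\mathcal B$, with corresponding quantities $M_f$ and $g_f$.

**Lemma 3.** For complex $\theta$ and $\kappa=2q(\cos\theta-1)$,
$$y_U(\theta)=\sum_{T\subset U}\kappa^{|T|}H_T.\tag{5}$$
If $U$ consists of two blocks $L,R$, then
$$M(L,R)\,y_U=y_Ly_R+\sum_{i\in L,\,j\in R}\xi_{ij}\pi_{ij}\,y_{<i}\,y_{>j},\qquad \pi_{ij}=q^2r_I\frac{Y_IY_{<i}Y_{>j}}{Y_LY_R}.\tag{6}$$
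Here $<i$, $I$ and $>j$ denote the sites of $U$ before $i$, strictly between $i$ and $j$, and after $j$. Finally, for a diagram $S$,
$$\mu_{\mathcal B}(S\subset\Gamma)=q^{2|S|}H^S\prod_{e\in S}g_{f_e},\qquad \mu_{\mathcal B}(S\subset\Gamma,N=0)=g_{f_0}\,\mu_{\mathcal B}(S\subset\Gamma),\tag{7}$$
where $H^S$ is the product over blocks $B$ of $H_T$ computed in $B$, with $T$ the set of endpoints of $S$ in $B$.

*Proof.* Expanding $\omega_\gamma$ gives $Y_Uy_U=\sum_S\xi_S\,\mu^0(e^{i\theta D};S\subset\gamma)$, summed over all structures $S$. The event $S\subset\gamma$ depends only on the sites covered by $S$, endpoints included, and forces their letters to sum to zero. Hence
$$Y_Uy_U=\sum_S\xi_S\,\mu^0(S\subset\gamma)\,(1+\kappa)^{\#\text{uncovered sites}}.$$
Expand the last factor over subsets $T$ of the uncovered sites. For fixed $T$ the sum over $S$ factorises over the intervals of $U\setminus T$, which gives (5). Grouping instead by the outermost pair of $S$ that spans the cut gives (6).

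For (7), the event $S\subset\Gamma$ says that the endpoints carry the correct signs and that the word on each $f_e$ has no unmatched letter. On this event the other pairs are those of the words on the faces, and $N$ is that of the word on $f_0$.

Two sites of one block that are separated by an endpoint lie in different faces, because the other endpoint is outside the block. So the nonempty sets $f\cap B$ are exactly the intervals left in $B$ after deleting the endpoints. Summing over the word on each face gives (7). ∎

## 3. Two lemmas

The first lemma is in the spirit of replica coupling [16]. Its moving exponent is borrowed from Gross's proof of hypercontractivity [9].

**Lemma 4.** Fix an integer $P\ge2$. For $\varepsilon\le1/4$ there is $\lambda=\lambda(\varepsilon,P,z_0)\ge\varepsilon^2$, tending to $0$ with $\varepsilon$, with the following property. If $\mu$ is a deterministic law on subsets $\Gamma$ of a finite set of pairs and satisfies (3), then
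$$\mathbb E\,\mu(\omega_\Gamma)^s\le\sum_S\lambda^{|S|}\mu(S\subset\Gamma)^2\qquad(|s|\le P).$$

*Proof.* Let $O=|\Gamma\cap\Gamma'|$ for two independent samples. The right side equals $\mu^{\otimes2}((1+\lambda)^O)\ge1$. By Jensen's inequality it suffices to treat $s=\pm P$.

For $s=P$, expand in $P$ independent samples. A pair lying in exactly one sample contributes $1$, and a pair lying in several contributes at most $(1+\varepsilon)^P$. Hölder's inequality over pairs of samples gives the bound $\mu^{\otimes2}((1+\varepsilon)^{P^3O})$.

For $s=-P$, set for $t\in[0,1]$
$$\omega^t=1+t\xi,\qquad M_t=\mu(\omega^t_\Gamma),\qquad s=s(t)=(P+2)e^{1-t}-2,\qquad \phi(t)=\mathbb EM_t^{-s}.$$
By (3), $M_t\ge\mu(\Gamma=\emptyset)>0$, so we may differentiate under the expectation. Let $\mu_t$ be $\mu$ reweighted by $\omega^t_\Gamma$.

Fix a pair $e$. Let $M^e$ and $\pi$ be the values of $M_t$ and $\mu_t(e\in\Gamma)$ when $\xi_e$ is set to zero. They are independent of $\xi_e$, and
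$$M_t=M^e(1+t\xi_e\pi),\qquad \mu_t(e\in\Gamma)=\frac{\pi(1+t\xi_e)}{1+t\xi_e\pi}.$$
By (3), $\pi\le z_0/(1+z_0)$, so $1+t\xi_e\pi\ge1/(1+z_0)$. Since $\mathbb E\xi_e=0$, the contribution of $e$ to $\phi'$ is
$$-s\,\mathbb E\Big[(M^e)^{-s}\pi\xi_e\big((1+t\xi_e\pi)^{-s-1}-1\big)\Big]\le C\varepsilon^2\,\mathbb E[(M^e)^{-s}\pi^2].$$
The event $|\xi_e|\le1/2$ has probability at least $3/4$. On it, $M_t\le\frac32M^e$ and $\mu_t(e\in\Gamma)\ge\pi/3$. So the contribution is at most $C_0\varepsilon^2\,\mathbb E[M_t^{-s}\mu_t(e\in\Gamma)^2]$, with $C_0=C_0(P,z_0)$.

Sum over $e$ and use $s'=-(s+2)$. With $V=M_t^2\,\mu_t^{\otimes2}(e^{C_0\varepsilon^2O})$, Jensen's inequality and $\log u\le u-1$ give
$$\phi'\le\mathbb E\Big[M_t^{-s}\big((s+2)\log M_t+C_0\varepsilon^2\mu_t^{\otimes2}(O)\big)\Big]\le\mathbb E\big[M_t^{-s}\log(M_t^sV)\big]\le\mathbb EV-\phi .$$
Now $\mathbb EV\le\mu^{\otimes2}\big([(1+\varepsilon^2)e^{C_0\varepsilon^2}]^O\big)$. This bound does not depend on $t$ and is at least $\phi(0)=1$. It therefore bounds $\phi(1)=\mathbb EM_1^{-P}$. ∎

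**Lemma 5.** Let $0<\delta\le1/32$. For a partition of $n$ sites with $k$ cuts, the sums over diagrams satisfy
$$\sum_S\delta^{|S|}\prod_{e\in S}\langle f_e\rangle^{-3}\le(1-2\delta)^{-k},\qquad \sum_{S\ne\emptyset}\delta^{|S|}\prod_{\text{all }f}\langle f\rangle^{-3}\le C_k\,\delta\,(n+1)^{-3}.$$
In the second sum, the diagrams whose faces all have fewer than $n-d$ sites contribute at most $\rho_k(d)(n+1)^{-3}$, where $\rho_k(d)\to0$ as $d\to\infty$.

*Proof.* Assign each pair $e$ to the leftmost cut that it spans. Record the numbers $(a_e,b_e)$ of sites of $f_e$ before and after that cut. The pairs assigned to one cut are nested, and we list their records from the inside out.

These $k$ lists determine $S$. To see this, process the cuts from right to left. When $e$ is reached, all pairs inside it are known. Its endpoints are found by walking outwards from the cut past $a_e$ and $b_e$ sites not yet covered. Since $\sum_{a,b\ge0}(1+a+b)^{-3}<2$, the first bound follows.

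For the second bound, let $f_*$ be a largest face. The $|S|+1$ numbers $\langle f\rangle$ sum to $n-|S|+1\ge(n+1)/2$. Hence
$$\langle f_*\rangle^{-3}\le8^{|S|+1}(n+1)^{-3}.$$
Place the sites on a circle, with an extra cut between the last and first sites. Both sides of every pair now contain a cut. Open the circle at a point on the boundary of the region $f_*$, so that $f_*$ becomes the outer face, and encode $S$ as before.

To decode on the circle we need only the $k+1$ lists and the identity of the first cut. So the second sum is at most
$$8(k+1)\big[(1-16\delta)^{-k-1}-1\big](n+1)^{-3}.$$
Finally, $n-|f_*|=\sum_e(a_e+b_e+2)$. The last claim follows by taking the tail of this convergent sum over lists, which does not depend on $n$. ∎

## 4. The main induction

**Proposition 6.** Let $p\ge200$ and $P\ge4p$ be integers, and put $b=2^{-12}$. There are $\tau\ge10$, $\eta\in(0,10^{-4}]$, $A\ge1$ and $\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$ and all $n$:

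- **(M)** $\|M^{\pm1}\|_P\le(1+\eta)^k$ for every partition of $n$ sites with $k$ cuts.
- **(y)** $\|y_n(\theta)\|_4\le b\,(\tau/(\theta^2n))^{1/2}$ whenever $\theta\in[0,\pi]$ and $\theta^2n\ge\tau$.
- **(r)** $\|r_n\|_p\le A(n+1)^{-3/2}$.

*Proof.* The constants are chosen in the order $\tau,\eta,A,\varepsilon_0$, and dependence on $A$ is always displayed. The statements are trivial for $n\le1$. Assume them for sizes below $n$, and consider a partition of $n$ sites with $k\ge1$ cuts.

**Preliminary bounds.** For a face with fewer than $n$ sites, (2) gives $\|g_f\|_8\le\|r_f\|_{16}\|M_f\|_{16}$. The variables $g_f$ of distinct faces are independent, and their partitions have at most $k+2|S|$ cuts in total. Independence of the blocks gives $\|H^S\|_8\le(1+\eta)^{4|S|}$. By (7),
$$\|\mu_{\mathcal B}(S\subset\Gamma)\|_4\le(1+\eta)^k(2^6A)^{|S|}\prod_{e\in S}\langle f_e\rangle^{-3/2}.\tag{8}$$
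For $S\ne\emptyset$, the same bound holds for $\mu_{\mathcal B}(S\subset\Gamma,N=0)$ with an extra factor $A\langle f_0\rangle^{-3/2}$.

Put $\delta=2^{12}A^2\lambda$, which is as small as we wish once $\varepsilon_0$ is small. Lemma 5 gives
$$\sum_{S\ne\emptyset}\lambda^{|S|}\|\mu_{\mathcal B}(S\subset\Gamma,N=0)\|_4^2\le C_kA^4\lambda\,(n+1)^{-3}.\tag{9}$$

In (6), $\pi_{ij}/(q^2r_I)$ is the product of $M(I\cap L,I\cap R)$, of $H_{\{i\}}$ computed in $L$, and of $H_{\{j\}}$ computed in $R$. Using $L^{200}$ for $r_I$ and $L^{600}$ for these three factors,
$$\|\pi_{ij}\|_{100}\le32A(j-i)^{-3/2}.\tag{10}$$

Order the pairs spanning the cut by length. Then $\pi_{ij}$ depends only on $\mathcal F$ and on earlier pairs. For any coefficients $a_{ij}$ with this property, Burkholder's square function inequality [4] and Minkowski's inequality give
$$\Big\|\sum\xi_{ij}a_{ij}\Big\|_s\le C\varepsilon\Big(\sum\|a_{ij}\|_s^2\Big)^{1/2},\qquad 2\le s\le100.\tag{11}$$
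This also holds conditionally on $\mathcal F$. Note that at most $\ell$ pairs of length $\ell$ span a cut.

**Step 1: (M).** Apply Lemma 4 conditionally on $\mathcal F$, and then (8) and Lemma 5:
$$\mathbb EM^{\pm P}\le(1+\eta)^{2k}(1-2\delta)^{-k}\le(1+\eta)^{3k}\le(1+\eta)^{Pk}.$$

**Step 2: (y).** Suppose first that $\tau\le\theta^2n\le8\tau$. For $u>0$ we have $(u-1)^4\le u^4+u^{-4}-2$. So (M) gives
$$\|H_T-1\|_4^4\le2\big((1+\eta)^{8|T|}-1\big)\le\eta\,81^{|T|}.$$
On $[0,\pi]$ we have $|\kappa|\le\theta^2/2$ and $|1+\kappa|\le e^{-c\theta^2}$, with $c=c(z_0)>0$. By (5),
$$\|y_n\|_4\le|1+\kappa|^n+\eta^{1/4}(1+3|\kappa|)^n\le e^{-c\tau}+\eta^{1/4}e^{12\tau}.$$
Choose $\tau$, and then $\eta$, so that this is at most $b/3$. This proves (y) in this range.

Now suppose $\theta^2n>8\tau$, and put $u=(\tau/(\theta^2n))^{1/2}$. Then $n>8$ and $n^{-1/2}\le u\le1$. For $n/8\le m<n$, the induction hypothesis and $|y_m|\le1$ give
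$$\|y_m\|_6\le\|y_m\|_4^{2/3}\le2(bu)^{2/3}.$$
Apply (6) with the cut in the middle. If $j-i\le n/4$, both $<i$ and $>j$ have at least $n/8$ sites. The remaining pairs satisfy $\sum(j-i)^{-3}\le C/n$. By independence,
$$\|\pi_{ij}y_{<i}y_{>j}\|_5\le\|\pi_{ij}\|_{30}\|y_{<i}\|_6\|y_{>j}\|_6.$$
Using $\|M^{-1}\|_{20}\le2$, (10) and (11), we obtain
$$\|y_n\|_4\le8(bu)^{4/3}+C\varepsilon A\big((bu)^{4/3}+n^{-1/2}\big).$$
The first term is at most $bu/2$. So is the second when $\varepsilon A$ is small.

**Step 3: (r).** For $n<4p$ it suffices that $A\ge(4p)^{3/2}$. Otherwise use $4p$ blocks of nearly equal size. By (4), Hölder's inequality in $\theta$, and independence,
$$\mathbb Eg^{4p}\le\prod_B\int\mathbb E|y_B|^{4p}\,d\nu\le\prod_B\int\min\Big\{1,\frac{\tau^2}{\theta^4|B|^2}\Big\}\,d\nu .$$
Thus $\|g\|_{4p}\le A_0(n+1)^{-3/2}$, where $A_0$ depends only on $\tau$ and $p$.

By (2), $r_nM=g\,\mu_{\mathcal B}(\omega_\Gamma\mid N=0)$. Lemma 4 therefore gives, for $|s|\le P$,
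$$\mathbb E(r_nM)^s\le\mathbb E\Big[g^{s-2}\sum_S\lambda^{|S|}\mu_{\mathcal B}(S\subset\Gamma,N=0)^2\Big].\tag{12}$$
Take $s=2p$. Cauchy–Schwarz and (9) yield
$$\mathbb E(r_nM)^{2p}\le A_0^{2p-2}\,(A_0^2+CA^4\lambda)\,(n+1)^{-3p}\le2A_0^{2p}(n+1)^{-3p}$$
once $\varepsilon_0$ is small. Since $\|M^{-1}\|_{2p}\le2^{4p}$, statement (r) follows with
$$A=\max\{2^{4p+1}A_0,\ (4p)^{3/2}\}.$$
None of the conditions on the constants depends on $n$. ∎

Estimates (8)–(12) now hold for all sizes.

## 5. The matching lower bound

**Proposition 7.** If $P$ in Proposition 6 is large enough in terms of $p$ and $z_0$, then $\|r_n^{-1}\|_p\le C(n+1)^{3/2}$.

*Proof.* Put $\alpha=10^{-3}$. For a block $B$ with $m$ sites, let $\bar H_k$ be the average of $H_T$ over the $k$-subsets of $B$. Define
$$W_B=\frac4\alpha\sum_{k=0}^m e^{-\alpha k}\big(\bar H_k+\bar H_k^{-1}\big)\ge8000.$$
By (M) and Jensen's inequality, $\|\bar H_k^{\pm1}\|_P\le e^{\alpha k/2}$. Hence $\|W_B\|_P\le C$.

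Let $\Lambda(t)=\mu_B(e^{tN})$ for $t\ge0$. Given $N$, we have $D\ge(1-\alpha)N$ with probability at least $\alpha/4$. So
$$\mu_B(e^{tD})\le\Lambda(t)\le\frac4\alpha\,\mu_B(e^{tD/(1-\alpha)}).$$
By (5), $\mu_B(e^{tD})=\sum_k\binom mk(2q(\cosh t-1))^k\bar H_k$. It follows that, for an absolute constant $t_0>0$,
$$W_B^{-1}e^{(1-5\alpha)qt^2m}\le\Lambda(t)\le W_B\,e^{(1+5\alpha)qt^2m}\qquad(0\le t\le t_0).\tag{13}$$

For $n\le3$ the proposition follows from $r_n\ge(1-2q)^n/Y_n$. For $n\ge4$, use three blocks of a common size $m$, followed by one, two or three singletons. Let $W$ be the largest of the three $W_B$. We claim that
$$g\ge c\,W^{-C_1}n^{-3/2},\qquad C_1=C_1(z_0).\tag{14}$$
Set $v=75\log W$, and define $t>0$ by $qt^2m=v$.

*Case 1: $5t/4>t_0$.* Then $m\le C(z_0)\log W$. The word consisting only of dots gives $g\ge(1-2q)^n\prod_BY_B^{-1}$. For each of the three blocks, $Y_B^{-1}=\bar H_m\ge e^{-\alpha m}/W$. This proves (14).

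*Case 2: $5t/4\le t_0$.* In each of the three blocks,
$$\mu_B(e^{tN};\,tN>\tfrac52v)\le e^{-5v/8}\Lambda(\tfrac54t),\qquad \mu_B(e^{tN};\,tN<\tfrac32v)\le e^{3v/8}\Lambda(\tfrac34t).$$
By (13), each is at most $We^{0.946v}$, while $\Lambda(t)\ge W^{-1}e^{0.995v}$. Together they are at most $\Lambda(t)/2$. Since $\Lambda(t)\ge1$,
$$\mu_B(\tfrac32v\le tN\le\tfrac52v)\ge\tfrac12e^{-5v/2}\ge W^{-225}.$$

Any values $N_1,N_2,N_3$ in this window satisfy the strict triangle inequalities. Choose $h'\in\{N_3,N_3+1\}$ with $N_1+N_2+h'$ even. The three blocks carry the path along
$$0\to N_1\to h'\to h'-N_3,$$
keeping it nonnegative, with conditional probability $\prod_a(N_a+1)^{-1}$. The singletons then finish at $0$ with probability at least $c$. Since $N_a\le\frac52\sqrt{qmv}$, this proves (14).

Take $P\ge C_1(4p+4)$, so that $\|g^{-1}\|_{4p+4}\le Cn^{3/2}$. Apply (12) with $s=-2p$. Cauchy–Schwarz, (9) and $\|g\|_4\le\|r_n\|_8\|M\|_8$ give
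$$\mathbb E(r_nM)^{-2p}\le Cn^{3p+3}n^{-3}.$$
Finally, $\|r_n^{-1}\|_p\le\|(r_nM)^{-1}\|_{2p}\|M\|_{2p}$. ∎

## 6. Locality and a Gaussian limit

For blocks $B_0,\dots,B_k$ we have $M_{\mathcal B}=\prod_{a<k}M(B_a,\,B_{a+1}\cdots B_k)$. Define $M^{(d)}_{\mathcal B}$ by keeping, in each factor $M(L,R)$, only the last $d$ sites of $L$ and the first $d$ sites of $R$. Shorter intervals are kept whole.

**Lemma 8.** If $\varepsilon_0$ is small enough, then $M_{\mathcal B}/M_{\mathcal B}^{(d)}\to1$ in probability as $d\to\infty$. The convergence is uniform over all sizes and all partitions with a given number of cuts.

*Proof.* For consecutive intervals $J,K,J'$ put
$$Q(J,K,J')=\frac{Y_{JK}Y_{KJ'}}{Y_{JKJ'}Y_K}=\frac{M(K,J')}{M(JK,J')},\qquad \varrho(d)=\sup_{|K|\ge d}\|Q-1\|_4 .$$
By (M), $\|Q\|_{28}\le4$. Truncating one side of one factor multiplies it by such a $Q$ with $|K|=d$. So it suffices to show $\varrho(d)\to0$.

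Split $K$ into halves $L,R$, and put $L'=JL$ and $R'=RJ'$. Then
$$1-Q=\frac{M(L',R')M(L,R)-M(L',R)M(L,R')}{M(L',R')M(L,R)}.$$
Expand the four factors of the numerator by (6) at $\theta=0$. By (10) and (11), discarding pairs with $j-i>d/4$ changes each by $O(d^{-1/2})$ in $L^{100}$.

For a retained pair, replacing $L$ by $L'$ multiplies $\pi_{ij}$ by $1+u_i=Q(J,L_{<i},L_{\ge i})$. Replacing $R$ by $R'$ multiplies it by an analogous factor $1+v_j$. The variables $u_i$ and $v_j$ are independent, and their middle intervals have at least $d/8$ sites. Interpolating between $L^4$ and $L^{28}$ gives
$$\|u_iv_j\|_7=\|u_i\|_7\|v_j\|_7\le C\varrho(d/8).$$

Write $\Sigma_a=\sum\xi_{ij}\pi_{ij}a_{ij}$, summed over retained pairs. Up to an error $O(d^{-1/2})$ in $L^5$, the numerator is
$$(1+\Sigma_1)\Sigma_{uv}-\Sigma_u\Sigma_v.$$
We may assume $\varepsilon A\le1$. Then (11) gives $\|1+\Sigma_1\|_{30}\le C$ and $\|\Sigma_{uv}\|_6\le C\varepsilon A\varrho(d/8)$.

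For the last product, let $\mathcal F$ be generated by the weights inside $L'$ and inside $R'$, and put $\bar\pi=\mathbb E[\pi^{12}\mid\mathcal F]^{1/12}$. Conditional Cauchy–Schwarz and the conditional form of (11) give
$$\mathbb E\big[|\Sigma_u\Sigma_v|^6\mid\mathcal F\big]^{1/3}\le C\varepsilon^4\sum_{i,j}\sum_{i',j'}\big(\bar\pi_{ij}\bar\pi_{i'j'}u_iv_{j'}\big)^2 .$$
Take $L^3$ norms, using $L^{84}$ for each $\bar\pi$ and $L^7$ for $u_iv_{j'}$. This yields $\|\Sigma_u\Sigma_v\|_6\le C(\varepsilon A)^2\varrho(d/8)$.

The reciprocal of the denominator is bounded in $L^{20}$. Hence
$$\varrho(d)\le C\varepsilon A\,\varrho(d/8)+Cd^{-1/2}.$$
As $\varrho$ is bounded, it tends to $0$ when $C\varepsilon A<1$. ∎

**Lemma 9.** There is $\sigma>0$ with the following property. Take a fixed number, at least four, of disjoint blocks with $|B|/n\to s_B>0$, and put $s=\sum s_B$. Then
$$\mathbb E\int_0^{\pi\sqrt n}(1+u^2)\Big|\prod_By_B(u/\sqrt n)-e^{-\sigma^2su^2/2}\Big|\,du\to0 .$$

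*Proof.* Fix $k$. Suppose the $k$ points of $T$ are more than $4d$ apart, and equally far from the ends of the block. The truncation in Lemma 8 replaces $H_T$ by $\prod_{t\in T}V_t^{(d)}$. These factors are independent translates of a single variable, each depending only on sites within distance $d$ of $t$, and $\|(V_t^{(d)})^{\pm1}\|_4\le4$.

Both $H_T$ and this product are bounded in $L^4$. So their difference tends to zero in $L^2$ as $d\to\infty$, uniformly in $T$ and the block. The case $k=1$ shows that $\mathbb EV_t^{(d)}$ converges to some $\bar v\in[1/4,4]$.

For fixed $d$, the proportion of $k$-subsets that are separated in this way tends to one as the block grows. Two random subsets are also far from each other with probability tending to one. So the average of the products has variance tending to zero. Letting $d\to\infty$ afterwards shows that $\bar H_k\to\bar v^k$ in $L^2$.

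Since $\|\bar H_k\|_2\le4^k$, we may pass to the limit term by term in (5). This gives $y_B(u/\sqrt n)\to e^{-q\bar v s_Bu^2}$ in $L^2$. Put $\sigma^2=2q\bar v$. By (y) and independence, $\mathbb E\prod_B|y_B(u/\sqrt n)|\le C(1+u^2)^{-2}$, with $C$ depending on the $s_B$. Dominated convergence completes the proof. ∎

## 7. Proof of Theorem 1

Apply the preceding results with an integer moment exponent at least $\max\{200,10p\}$.

### Pairing probabilities

Let $I$ be the set of sites strictly between $i$ and $j$, and let $I'=[n]\setminus[i,j]$. By (1),
$$G_{ij}=w_{ij}\frac{Z_IZ_{I'}}{Z_n}=\frac{w_{ij}}{(1+2\sqrt z)^2}\cdot\frac{r_Ir_{I'}}{r_n}\cdot M(<i,>j)\,H_{\{i,j\}} .$$
Here $\langle I\rangle=\ell$ and $\langle I'\rangle=n-\ell$. Propositions 6 and 7 and Hölder's inequality bound $R_{ij}^{\pm1}$ in $L^{2p}$. This also gives the upper bound on $\mathbb EG_{ij}^k$.

For the lower bound, each of the events $w_{ij}\ge z/2$ and $R_{ij}\ge1/(4C)$ has probability at least $3/4$. This proves (b).

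### Finite-dimensional distributions

Fix $0<t_1<\dots<t_l<1$. Cut $[n]$ after each $\lfloor nt_a\rfloor$, and divide each resulting piece into four nearly equal blocks. Let $\mathbf e$ be the standard Brownian excursion. For a compactly supported Lipschitz function $\varphi$, put
$$\Psi=\varphi\big((h(\lfloor nt_a\rfloor)/\sqrt n)_a\big)-E\,\varphi\big((\sigma\mathbf e(t_a))_a\big).$$

*Independent blocks.* The transition density of Brownian motion with variance $\sigma^2$, killed at $0$, is
$$k_s(a,a')=\frac2\pi\int_0^\infty\sin(au)\sin(a'u)\,e^{-\sigma^2su^2/2}\,du .$$
Substitute $\theta=u/\sqrt n$ in (4) and apply Lemma 9. For a piece of length about $sn$, the following limits hold in probability, locally uniformly in $a,a'$:

- $\sqrt n$ times its transition probability from $\lfloor a\sqrt n\rfloor$ to $\lfloor a'\sqrt n\rfloor$ tends to $k_s(a,a')$.
- $n$ times its transition probability from $0$ to $\lfloor a'\sqrt n\rfloor$, or in the reverse direction, tends to $\partial_1k_s(0,a')$.

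In the same way,
$$n^{3/2}g\to c_0=\frac2\pi\int_0^\infty u^2e^{-\sigma^2u^2/2}\,du\quad\text{in probability}.\tag{15}$$
The joint density of $(\sigma\mathbf e(t_a))_a$ is
$$c_0^{-1}\,\partial_1k_{t_1}(0,a_1)\,k_{t_2-t_1}(a_1,a_2)\cdots k_{t_l-t_{l-1}}(a_{l-1},a_l)\,\partial_1k_{1-t_l}(0,a_l).$$
Convergence of Riemann sums therefore gives
$$\mu_{\mathcal B}(\Psi\mid N=0)\to0\quad\text{in probability}.\tag{16}$$
Both (15) and (16) remain true if each block is shortened by a bounded number of sites.

*Restoring the weights between blocks.* Expanding $\omega_\Gamma$,
$$n^{3/2}r_nM\,G_n(\Psi)=\sum_S\xi_S\,n^{3/2}\mu_{\mathcal B}(\Psi;\,S\subset\Gamma,N=0).\tag{17}$$
The terms are orthogonal in $L^2$, and $\mathbb E\xi_S^2\le\lambda^{|S|}$. Use the bound following (8) and the last part of Lemma 5. They show that the diagrams with no face of size at least $n-d$ contribute an amount tending to zero in $L^2$ as $d\to\infty$, uniformly in $n$.

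Each remaining diagram has all its endpoints within distance $d$ of the cuts or of the ends of $[n]$. There are boundedly many such diagrams. For large $n$, the largest face $f_*$ consists of the original blocks, each shortened by at most $d$ sites at its ends.

Given $S\subset\Gamma$ and $N=0$, the word on $f_*$ has the product law of these shortened blocks, conditioned to have no unmatched letter. Its heights at the cuts differ from those of the full word by at most $d$. So by (16), the conditional mean of $\Psi$ tends to zero in probability. The factor $n^{3/2}\mu_{\mathcal B}(S\subset\Gamma,N=0)$ is bounded in $L^4$.

Thus (17) tends to zero in probability. Since $(n^{3/2}r_nM)^{-1}$ is bounded in $L^1$, we conclude that $G_n(\Psi)\to0$ in probability.

### Tightness

Let $n\ge16$, and let $J$ be an interval of $m\le n/2$ sites. Write $N_J$ for the number of unmatched letters of the word restricted to $J$. It bounds the height increment across $J$.

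Take $J$ as a block. Divide the longer complementary interval into four nearly equal blocks $B_1,\dots,B_4$, and keep the other one whole. By (4) and the remark following it,
$$\mu_{\mathcal B}(N_J\ge a,\,N=0)\le\mu_J(N\ge a)\int\prod_{i=1}^4|y_{B_i}|\,d\nu .$$
By independence, (y), and (13) with $t=t_0/\sqrt m$, the expectation of the right side is at most $Cn^{-3/2}e^{-t_0a/\sqrt m}$.

Put $\zeta=G_n(N_J\ge a)\le1$. The expectation of the left side is $\mathbb E[r_nM\zeta]$. Hence
$$\mathbb E\zeta\le\mathbb E\zeta^{1/2}\le\big(\mathbb E[r_nM\zeta]\;\mathbb E(r_nM)^{-1}\big)^{1/2}\le Ce^{-t_0a/(2\sqrt m)} .$$
So $\mathbb E\,G_n(|h(j)-h(i)|^4)\le C|j-i|^2$. By Kolmogorov's criterion the averaged laws of the rescaled height are tight. The random laws are therefore tight as well, and the preceding step identifies every subsequential limit. This proves (c).

### Free energy

Take four nearly equal blocks, and use (17) with $\Psi$ replaced by $1$. As above, discard the diagrams with no face of size at least $n-d$. In each remaining term use (7), and replace $n^{3/2}g_{f_*}$ by $c_0$ using (15). Then replace $M$ and $H^S$ by their truncations from Lemma 8, at a sufficiently large distance.

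This approximates $n^{3/2}r_n$, to any desired accuracy in probability for large $n$, by a fixed function of finitely many weights. These weights join sites near the cuts and the ends, and their joint law does not depend on $n$. Hence $n^{3/2}r_n$ converges in law. Its positive and negative moments of order $p$ are bounded, so $\mathbb E\log(n^{3/2}r_n)$ converges.

Next let $a_n=\mathbb E\log Y_n$. By Jensen's inequality, $\mathbb EM=1$ and (M),
$$-\log2\le a_{n+m}-a_n-a_m\le0.$$
By Fekete's lemma, $F'=\lim a_n/n=\inf a_n/n$ exists and $b_n=a_n-nF'$ is bounded.

By Lemma 8 and uniform integrability, $b_{2n}-2b_n=\mathbb E\log M([1,n],[n+1,2n])$ converges. Thus $\limsup b_n-\liminf b_n$ is at most half of itself, and $b_n$ converges.

Now (1) gives the expansion in (a), with $F=\log(1+2\sqrt z)+F'$. If $w$ is not constant, then
$$F'\le\tfrac12a_2=\tfrac12\,\mathbb E\log(1+q^2\xi_{12})<0.$$
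This completes the proof of Theorem 1. ∎

## 8. Proof of Theorem 2

**(a)** By dominated convergence, $e^{\beta X}\to1$ in every $L^P$ as $\beta\downarrow0$. So Theorem 1 applies for small $\beta$.

**(b)** Let $L_n=\mathbb E\log Z_n\ge0$. For $\beta\ge\beta_1$ we have $Z_n(\beta)\le Z_n(\beta_1)^{\beta/\beta_1}$. Jensen's inequality then gives $L_n\le C_2\beta n$, where $C_2$ does not depend on $\beta$.

We first show that deleting $k$ sites costs little:
$$L_{n-k}\ge(1-2k/n)L_n\ge L_n-2C_2\beta k.\tag{18}$$
Fix the weights. The Gibbs variational principle says that $\log Z_U$ is the maximum, over laws on structures on $U$, of the entropy plus the mean of $\beta\sum_{e\in\gamma}X_e$.

Sample $\gamma$ from $G_n$, and keep only its pairs inside an independent uniform $(n-k)$-subset $U$. Every possible pair lies inside $U$ with the same probability $\rho\ge1-2k/n$. Averaged over $U$, the energy term is multiplied by $\rho$.

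Shearer's inequality [5] says that retaining each coordinate of a random vector with probability $\rho$ retains, on average, at least a fraction $\rho$ of its entropy. Apply it to the indicators of the pairs. The average of $\log Z_U$ is then at least $\rho\log Z_n$, which proves (18).

Choose $x\ge4C_2+2$ with $\vartheta=\mathbb P(X\ge x)\in(0,1)$, and put
$$k=\Big\lfloor\frac{\log n}{2\log(1/\vartheta)}\Big\rfloor .$$
On $[2n]$, for $0\le s<\lfloor n/k\rfloor$, let stem $s$ consist of the $k$ nested pairs joining $(sk,(s+1)k]$ to its translate by $n$. Each stem leaves $n-k$ sites inside and $n-k$ outside.

Every pair of every other stem joins the inside of stem $s$ to its outside. So the weights of all the stems are independent of the two partition functions inside and outside stem $s$.

Call a stem *good* if all its energies are at least $x$. The stems are good independently, each with probability at least $n^{-1/2}$. So a good stem exists with probability tending to one. Force the first good stem to be present. If there is none, leave the sites of stem $0$ unpaired and fold its inside and outside separately. This gives
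$$L_{2n}\ge2L_{n-k}+(1-o(1))\beta xk.$$
By (18), $\Delta_n\ge\beta k$ for all large $n$. This proves (b).

**(c)** Fix all the other energies, and regard $G=G_{ij}$ as a function of $x=X_{ij}$. Then $G'=\beta G(1-G)$. Integrating by parts,
$$\beta\int_0^\infty G(1-G)e^{-x}\,dx=\int_0^\infty Ge^{-x}\,dx-G(0)\le\int_0^\infty Ge^{-x}\,dx .$$
Average over the other energies and rearrange. ∎
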